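# Polynomial-time identity testing for depth-four circuits of bounded top and bottom fan-in, over every field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give explicit polynomial-size hitting sets for $\Sigma^{[k]}\Pi\Sigma\Pi^{[\delta]}$ circuits, for all constants $k,\delta$ and over every field. Polynomial time was previously known only for $k\le3$, for $\delta=1$, and for $\delta=2$ in characteristic zero. The result extends to sums of $k$ products of sparse polynomials of bounded individual degree, of divisors of such polynomials, or of sums of univariates. The proof adapts the Newton polytope and resultant ideas that Bhargava, Saraf and Volkovich used for sparse factorization. We show that the algebraic independence of long products is certified by a few vertex coefficients of Newton polytopes of resultants, each involving at most $k+1$ factors.

## 1. Introduction

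A $\Sigma^{[k]}\Pi\Sigma\Pi^{[\delta]}$ circuit computes a polynomial
$$P=\sum_{i=1}^k\prod_j f_{ij},\qquad f_{ij}\in\mathbb F[x_1,\dots,x_n],\quad \deg f_{ij}\le\delta ,$$
with an unbounded number of factors in each product. A *hitting set* for a class of polynomials is a set of points on which no nonzero member of the class vanishes identically. An explicit hitting set gives a deterministic black-box polynomial identity test (PIT).

Black-box PIT for unrestricted depth-four circuits nearly captures the general problem [AV]. Polynomial-time PIT for constant $k$ and $\delta$ has been a central open case since the work of Beecken, Mittmann and Saxena [BMS] and Gupta [Gup].

### 1.1 Previous results

Below, $S$ is the circuit size. See [KST] for an account as of November 2026.

| Case | Time | Characteristic | Source |
|---|---|---|---|
| constant $k$, $\delta=1$ | polynomial | any | Saxena–Seshadhri [SS] |
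| $k=3$, $\delta=2$ | polynomial | zero | Peleg–Shpilka [PS] |
| $k=3$, constant $\delta$ | polynomial | zero | Garg–Oliveira–Sengupta [GOS] |
| $k=3$, constant $\delta$ | polynomial | any | Guo–Wang [GW], with a squarefreeness hypothesis removed by Guo [Guo] |
| constant $k$, $\delta=2$ | polynomial | zero | Garg–Oliveira–Sengupta–Shalmon–Shpilka [GOSSS] |
| all $k,\delta$ | $S^{O(\delta^2k\log S)}$ | zero or large | Dutta–Dwivedi–Saxena [DDS] |

In particular, the case $(k,\delta)=(4,3)$ was open over every field.

Less is known when the factors are sparse polynomials of bounded *individual* degree. Bisht and Volkovich [BV] solved the case $k=2$. Chuyoon and Shpilka [CS] can compare two products of *divisors* of such polynomials, in zero or large characteristic. Saraf and Volkovich [SV] handle every constant $k$ when each whole product is multilinear. For $k\ge3$ in general, I know of no earlier bound better than the subexponential one for constant-depth circuits [LST].

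When the factors are sums of univariates, [DDS] gives a polynomial-time white-box test and an $S^{O(k\log\log S)}$-time black-box test, in zero or large characteristic. It leaves polynomial-time black-box testing open even for $k=3$.

### 1.2 New results

For a class $\mathcal C\subseteq\mathbb F[x_1,\dots,x_n]$, let $\mathcal P(\mathcal C;k,m,\Delta)$ consist of the polynomials $P$ of degree at most $\Delta$ with the following property. There are $f_1,\dots,f_m\in\mathcal C$ and a finite set $\mathcal T$ of power products of the $f_j$ such that
$$\operatorname{trdeg}_{\mathbb F}\mathcal T\le k\qquad\text{and}\qquad P\in\mathbb F[\mathcal T].$$
This includes every polynomial of degree at most $\Delta$ that is a sum of $k$ products with $m$ factors from $\mathcal C$ in total.

**Theorem 1.** *Let $\mathbb F$ be any field, let $n\ge2$, and let all other parameters be positive integers. Then $\mathcal P(\mathcal C;k,m,\Delta)$ has an explicit hitting set of size at most $m(3n\Delta)^k\,\Gamma$ in each of the following cases.*

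| | Class $\mathcal C$ of factors | $\Gamma$ |
|---|---|---|
| (a) | polynomials of degree at most $\delta$ | $n^{O((\delta+1)^{k+2})}$ |
| (b) | polynomials with at most $s$ monomials and individual degree at most $d$ | $n^{O(1)}(2ks)^{O((kd+1)^{k+1})}$ |
| (c) | divisors of nonzero polynomials in (b) | $n^{O(1)}(2ks)^{2^{O(k(d+1)^k)}}$ |
| (d) | sums of univariates of degree at most $d$ | $(nd)^{O(k^2)}$ |

*All implied constants are absolute.*

"Explicit" means computable deterministically in time polynomial in the size bound, and in $\log p$ if the characteristic is $p$. In characteristic zero the points are rational. In characteristic $p$ they lie over $\mathbb F_p$ or, as usual when that field is too small, over an extension of size polynomial in the bound.

**Corollary.** *Over every field, $\Sigma^{[k]}\Pi\Sigma\Pi^{[\delta]}$ circuits of size $S\ge n$ have explicit hitting sets of size $S^{O((\delta+1)^{k+2})}$. For all constants $k,\delta$, they therefore have deterministic polynomial-time black-box PIT.*

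Parts (b) and (c) give polynomial size for constant $k$ and $d$. Part (b) remains quasi-polynomial for constant $k$ and polylogarithmic $d$. Part (d) gives polynomial size for constant $k$ and answers the question of [DDS] above.

Theorem 1 follows from a specialization theorem. In its statement, "coefficients" means coefficients with respect to $Y$.

**Theorem 2.** *Let $A$ be an integral domain and $r,D\ge1$. Let $f_1,\dots,f_m\in A[Y_1,\dots,Y_r]$ be nonzero and of degree at most $D$. Suppose that the products*
$$T_i=\prod_{j=1}^m f_j^{e_{ij}}\qquad(i=1,\dots,r;\ e_{ij}\in\mathbb Z_{\ge0})$$
*are algebraically independent over $\operatorname{Frac}A$. Then there are at most $m(D+1)^r$ nonzero elements of $A$, called test elements, with these properties.*

1. *Each is an integer polynomial of degree at most $(D+1)^{r+1}$ in the coefficients of at most $r+1$ of the $f_j$.*
2. *If a ring homomorphism $\varphi$ from $A$ to a field $\mathbb F$ sends no test element to zero, then $\varphi(T_1),\dots,\varphi(T_r)\in\mathbb F[Y]$ are algebraically independent over $\mathbb F$.*

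The degree bound depends neither on the number of factors nor on their exponents.

### 1.3 The idea and its sources

We use two ideas from the factoring paper of Bhargava, Saraf and Volkovich [BSV].

The first is that vertices of Newton polytopes cannot cancel, because a face of a product is the product of the corresponding faces of its factors. This goes back to Ostrowski, and [BSV] credits its connection with sparsity to Dvir and Oliveira.

The second is that a substitution need not preserve irreducibility. It is enough to keep certain resultants nonzero. Each resultant involves few factors, and it is sparse because the eliminated variable has bounded degree. We do not need the Carathéodory counting step of [BSV].

We apply these ideas to algebraic independence. The products $T_i$ are independent exactly when, at some point with generalized power series coordinates, their orders of vanishing are linearly independent over $\mathbb Q$. Orders add over products, so it suffices to preserve the order of each factor. The vector of these orders is visible on one face of the Newton polytope of a resultant. We show that this face survives a substitution whenever certain vertex coefficients of much smaller resultants do.

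Reducing PIT to the preservation of algebraic independence is due to [BMS]. It was applied to product gates in [ASSS] and [DDS] through the Jacobian criterion, which we avoid. Detecting dimension by valuations is classical [BG], and [GW] uses orders of vanishing for $k=3$. The perturbed system in Section 2.2 is in the spirit of Canny's generalized characteristic polynomial [Can].

## 2. Two tools

### 2.1 Hahn series and vertex coefficients

For an algebraically closed field $K$, let $K((t^{\mathbb R}))$ be the field of *Hahn series*. These are the formal sums $\sum_\gamma c_\gamma t^\gamma$ with $c_\gamma\in K$ and well-ordered support in $\mathbb R$. This field is algebraically closed in every characteristic [Mac].

For a nonzero series $\theta$, let $\operatorname{ord}\theta$ be its least exponent and $\operatorname{lc}\theta$ the corresponding coefficient. Under multiplication, orders add and leading coefficients multiply.

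For a nonzero polynomial $V(z)$ with Hahn series coefficients, let $\operatorname{in}(V)\in K[z]$ be the coefficient of the least power of $t$ occurring in $V$. Since $K[z]$ is a domain,
$$\operatorname{in}(V_1V_2)=\operatorname{in}(V_1)\operatorname{in}(V_2).\tag{1}$$

Let $w$ be a real vector whose entries are linearly independent over $\mathbb Q$, and let $p=\sum_\alpha p_\alpha u^\alpha$ be a nonzero polynomial. The numbers $\langle w,\alpha\rangle$ are distinct, so a unique $\alpha$ in the support of $p$ minimizes $\langle w,\alpha\rangle$. It is a vertex of the Newton polytope of $p$. For this $\alpha$, define the *weight* and the *vertex coefficient* of $p$ by
$$\mu(p)=\langle w,\alpha\rangle,\qquad \operatorname{vc}(p)=p_\alpha .$$

**Lemma 3.** *Let $\xi=(\xi_i)$ be a tuple of nonzero Hahn series whose orders $w_i$ are linearly independent over $\mathbb Q$. Then the $\xi_i$ are algebraically independent over $K$. If also $\operatorname{lc}\xi_i=1$ for all $i$, then every nonzero $p\in K[u]$ satisfies*
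$$p(\xi)=\operatorname{vc}(p)\,t^{\mu(p)}+\text{higher terms}.$$

*Proof.* The nonzero terms $p_\alpha\xi^\alpha$ have distinct orders $\langle w,\alpha\rangle$. The term of least order cannot cancel. ∎

### 2.2 Resultants from multiplication matrices

Let $A$ be a domain and let $g_1,\dots,g_r\in A[Y]$ have degree at most $D$. Introduce variables $u=(u_0,\dots,u_r)$ and consider the system
$$Y_i^{D+1}+u_0\,g_i(Y)=u_i\qquad(i=1,\dots,r).\tag{2}$$
Let $B$ be the quotient of $A[u][Y]$ by these relations, and put $N=(D+1)^r$.

The $N$ monomials $Y^\beta$ with $\beta\in\{0,\dots,D\}^r$ form a basis of $B$ over $A[u]$. They span because the rewriting rule
$$Y_i^{D+1}\longrightarrow u_i-u_0g_i(Y)\tag{3}$$
lowers the degree in $Y$. They are independent even over $\operatorname{Frac}A[u]$. Indeed, in a graded monomial order the relations have pairwise coprime leading monomials $Y_i^{D+1}$, so they form a Gröbner basis.

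For $f\in A[Y]$, let $M_f\in A[u]^{N\times N}$ be the matrix of multiplication by $f$ in this basis.

**Lemma 4.**

1. *Suppose $\deg f\le D$. Every coefficient of $\det(Z\cdot\mathrm{Id}-M_f)\in A[u,Z]$ is an integer polynomial of degree at most $(D+1)^{r+1}$ in the coefficients of $g_1,\dots,g_r,f$.*
2. *Let $\psi:A[u]\to\Omega$ be a homomorphism to an algebraically closed field. There is a list $p_1,\dots,p_N\in\Omega^r$, containing every solution of the image of (2) under $\psi$, such that for all $f_0,\dots,f_m\in A[Y]$,*
$$\psi\Big(\det\sum_j z_jM_{f_j}\Big)=\prod_{a=1}^N\ \sum_j z_j\,(\psi f_j)(p_a).$$

*Proof.* (1) Reduce $fY^\beta$ by rule (3), treating the coefficients of $f$ and the $g_i$ as indeterminates. Each application of the rule to a term lowers its $Y$-degree by at least one and introduces at most one coefficient of some $g_i$. So the $(\beta',\beta)$ entry of $M_f$, if nonzero, has degree at most
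$$1+D+|\beta|-|\beta'|$$
in these indeterminates. The same bound holds for $Z\cdot\mathrm{Id}-M_f$. Along any permutation the bounds sum to $N(D+1)=(D+1)^{r+1}$.

(2) This is the classical eigenvalue theorem. The algebra $B\otimes_\psi\Omega$ is the quotient of $\Omega[Y]$ by the specialized relations. It has dimension $N$, and its multiplication matrices are the $\psi(M_f)$.

Take a composition series of this algebra as a module over itself. By the Nullstellensatz its factors are one-dimensional, each given by evaluation at a solution $p_a$. Every solution gives a simple quotient of the algebra, so it occurs in the list by the Jordan–Hölder theorem. In a basis adapted to the series, every $\psi(M_f)$ is triangular with diagonal entries $(\psi f)(p_a)$. ∎

## 3. Proof of Theorem 2

Let $K_0=\operatorname{Frac}A$, let $K$ be its algebraic closure, and let $\Omega=K((t^{\mathbb R}))$.

### Step 1. A point that witnesses independence

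Choose real numbers $\omega_1,\dots,\omega_r$ that are linearly independent over $\mathbb Q$. By Lemma 3, the assignment $T_i\mapsto t^{\omega_i}$ defines a $K_0$-embedding of $K_0(T_1,\dots,T_r)$ into $\Omega$. The field $K_0(Y)$ is algebraic over this subfield, since both have transcendence degree $r$. As $\Omega$ is algebraically closed, the embedding extends to $K_0(Y)$.

Let $\eta\in\Omega^r$ be the image of $Y$. All $\eta_i$ and all $f_j(\eta)$ are nonzero. Put $v_j=\operatorname{ord}f_j(\eta)$. Then
$$\sum_j e_{ij}v_j=\omega_i\qquad(i=1,\dots,r).\tag{4}$$
So the $v_j$ span a $\mathbb Q$-space of dimension at least $r$. Renumber the factors so that $v_1,\dots,v_r$ are linearly independent over $\mathbb Q$. From now on, use the construction of Section 2.2 with $g_i=f_i$ for $i\le r$.

### Step 2. Making this point a solution of (2)

Choose a real number $w_0$ outside the $\mathbb Q$-span of $v_1,\dots,v_r$, so negative that $w_0+v_i<(D+1)\operatorname{ord}\eta_i$ for all $i\le r$. Put
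$$\xi_0=t^{w_0},\qquad \xi_i=\eta_i^{D+1}+\xi_0f_i(\eta)\quad(i=1,\dots,r).$$
Then $Y=\eta$ solves (2) at $u=\xi$. For $i\ge1$, the order of $\xi_i$ is $w_i:=w_0+v_i$. The numbers $w_0,\dots,w_r$ are linearly independent over $\mathbb Q$. Weights and vertex coefficients will always refer to this vector $w$.

We may assume that $\operatorname{lc}\xi_i=1$ for all $i$. To see this, note that the $w_i$ freely generate a subgroup of $\mathbb R$ and that $K^\times$ is divisible. So there is a homomorphism $\kappa:(\mathbb R,+)\to K^\times$ with $\kappa(w_i)=(\operatorname{lc}\xi_i)^{-1}$. The map
$$\sum c_\gamma t^\gamma\longmapsto\sum\kappa(\gamma)c_\gamma t^\gamma$$
is a $K$-automorphism of $\Omega$ that preserves orders. Apply it to both $\eta$ and $\xi$. System (2) and the equalities $\operatorname{ord}f_j(\eta)=v_j$ still hold.

### Step 3. The test elements

For $j=1,\dots,m$, write
$$\det(Z\cdot\mathrm{Id}-M_{f_j})=\sum_{i=0}^N\chi_{ji}(u)Z^i,\qquad \chi_{jN}=1.$$
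The test elements are the vertex coefficients $\operatorname{vc}(\chi_{ji})$, for those $i<N$ with $\chi_{ji}\ne0$. There are at most $mN$ of them, and Lemma 4(1) gives property 1.

To prove property 2, fix a homomorphism $\varphi:A\to\mathbb F$ that sends no test element to zero. We may take $\mathbb F$ algebraically closed. Put $\Omega'=\mathbb F((t^{\mathbb R}))$, and define two homomorphisms on $A[u]$:

- $\psi:A[u]\to\Omega$ is the inclusion on $A$ and sends $u_i$ to $\xi_i$.
- $\psi':A[u]\to\Omega'$ is $\varphi$ on $A$ and sends $u_i$ to $t^{w_i}$.

For every nonzero $p\in A[u]$,
$$\begin{aligned}\psi(p)&=\operatorname{vc}(p)\,t^{\mu(p)}+\text{higher terms},\\ \psi'(p)&=\varphi(\operatorname{vc}(p))\,t^{\mu(p)}+\text{higher terms}.\end{aligned}\tag{5}$$
The first line is Lemma 3. The second is direct substitution, and its displayed coefficient may be zero.

Let $p_1,\dots,p_N$ and $p'_1,\dots,p'_N$ be the lists given by Lemma 4(2) for $\psi$ and $\psi'$. By Step 2 we may take $p_1=\eta$. Set $f_0=1$ and $v_0=0$. For $0\le j\le m$, write
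$$\theta_{aj}=f_j(p_a),\qquad\theta'_{aj}=(\varphi f_j)(p'_a).$$
We will find a single index $b$ such that $\operatorname{ord}\theta'_{bj}=v_j$ for all $j$.

### Step 4. Leading coefficients are units

Let $A'\subseteq K$ be obtained from $A$ by inverting the test elements. Let $\mathcal O$ be the integral closure of $A'$ in $K$. By hypothesis, $\varphi$ extends to $A'$. A homomorphism to an algebraically closed field extends along any integral ring extension [Lang, Ch. VII, §3]. So $\varphi$ extends further to a homomorphism $\varphi:\mathcal O\to\mathbb F$.

**Claim.** *If $\theta_{aj}\ne0$, then $c=\operatorname{lc}\theta_{aj}$ is a unit of $\mathcal O$. In particular, $\varphi(c)$ is defined and nonzero.*

This is clear for $j=0$. For $j\ge1$, Lemma 4(2) shows that $\theta_{aj}$ is an eigenvalue of $\psi(M_{f_j})$. Hence
$$\sum_i\psi(\chi_{ji})\,\theta_{aj}^{\,i}=0.$$
Among the indices $i$ with $\chi_{ji}\ne0$, let $E$ be the set of those minimizing $\mu(\chi_{ji})+i\operatorname{ord}\theta_{aj}$. By (5), the terms of least order give
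$$\sum_{i\in E}\operatorname{vc}(\chi_{ji})\,c^i=0.$$
Since $c\neq0$, we have $|E|\ge2$. Each coefficient in this equation is a test element or $1$, and hence is a unit of $A'$. Dividing by the top coefficient shows that $c$ is integral over $A'$. Dividing instead by the bottom coefficient and by $c^{\max E}$ shows that $c^{-1}$ is integral over $A'$. This proves the claim.

### Step 5. A face of the resultant survives

Consider
$$R(u,z)=\det\Big(\sum_{j=0}^m z_jM_{f_j}\Big)=\sum_\beta R_\beta(u)z^\beta .$$
It is nonzero, because $z_0^N$ has coefficient $1$. Let $\lambda$ be the minimum of $\mu(R_\beta)-\langle v,\beta\rangle$ over the $\beta$ with $R_\beta\ne0$. Define
$$G(z)=\sum_{\beta\text{ attaining }\lambda}\operatorname{vc}(R_\beta)\,z^\beta\ \in A[z].$$
Thus $G$ records the terms of $R$ on the face of its Newton polytope that minimizes the direction $(w,-v)$.

Apply $\psi$ or $\psi'$ to $R$, and substitute $t^{-v_j}z_j$ for $z_j$. By Lemma 4(2), the results are
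$$U=\prod_{a=1}^N\sum_{j=0}^m\theta_{aj}t^{-v_j}z_j,\qquad U'=\prod_{a=1}^N\sum_{j=0}^m\theta'_{aj}t^{-v_j}z_j .$$
By (5), they also satisfy
$$U=G\,t^\lambda+\text{higher terms},\qquad U'=\varphi(G)\,t^\lambda+\text{higher terms}.\tag{6}$$

Every linear factor displayed above is nonzero, since its $z_0$-coefficient is $1$. Let $\ell_a\in K[z]$ and $\ell'_a\in\mathbb F[z]$ be the results of applying $\operatorname{in}(\cdot)$ to the $a$-th factors of $U$ and $U'$. These are nonzero linear forms. By (1) and (6),
$$G=\prod_a\ell_a .$$

Each nonzero coefficient of $\ell_a$ has the form $\operatorname{lc}\theta_{aj}$. By the claim, $\ell_a\in\mathcal O[z]$, and $\varphi(\ell_a)$ involves exactly the same variables as $\ell_a$. Therefore $\varphi(G)=\prod_a\varphi(\ell_a)$ is nonzero. Now (1) and (6) give
$$\prod_a\ell'_a=\operatorname{in}(U')=\varphi(G)=\prod_a\varphi(\ell_a).\tag{7}$$

Since $p_1=\eta$, every $\theta_{1j}t^{-v_j}$ has order zero. So $\ell_1$ involves all of $z_0,\dots,z_m$, and so does $\varphi(\ell_1)$. By (7) and unique factorization in $\mathbb F[z]$, some $\ell'_b$ involves all of $z_0,\dots,z_m$.

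This means that the series $\theta'_{bj}t^{-v_j}$, for $0\le j\le m$, are all nonzero and have the same order. For $j=0$ that order is zero. Hence
$$\operatorname{ord}\,(\varphi f_j)(p'_b)=v_j\qquad(j=1,\dots,m).$$

### Step 6. Conclusion

By (4), the series $(\varphi T_i)(p'_b)$ has order $\omega_i$. By Lemma 3, these $r$ series are algebraically independent over $\mathbb F$. An algebraic relation among the polynomials $\varphi T_i$ would give one among their values at $p'_b$. So the $\varphi T_i$ are algebraically independent. ∎

## 4. Proof of Theorem 1

Extending the base field changes neither nonzeroness nor transcendence degree. For the analysis, we therefore assume that $\mathbb F$ is algebraically closed.

### 4.1 Reduction to at most $k$ variables

Let $P\in\mathbb F[\mathcal T]$ be a nonzero member of $\mathcal P(\mathcal C;k,m,\Delta)$. Discard zero factors and zero products. Choose a transcendence basis $T_1,\dots,T_r$ from $\mathcal T$, so that $r\le k$. If $r=0$, then $P$ is a nonzero constant and any point hits it. Assume $r\ge1$.

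Complete $T_1,\dots,T_r$ to a transcendence basis of $\mathbb F(x_1,\dots,x_n)$ by adding $n-r$ of the variables. Call the added variables $x'$ and the other $r$ variables $Y$. Then $T_1,\dots,T_r$ are algebraically independent over $\mathbb F(x')$.

Apply Theorem 2 with $A=\mathbb F[x']$, where $D\ge1$ bounds the $Y$-degrees of the $f_j$. Put
$$L=(D+1)^{k+1}.$$
We obtain at most $mL$ nonzero *test polynomials* in $\mathbb F[x']$. Each is a polynomial of degree at most $L$ in the $Y$-coefficients of at most $k+1$ factors.

**Lemma 5.** *If no test polynomial vanishes at $x'=a$, then $P(Y,a)\ne0$.*

*Proof.* This is the faithfulness argument of [BMS, ASSS]. Since $P$ is nonzero and algebraic over $\mathbb F(T_1,\dots,T_r)$, there is an identity
$$\sum_i Q_i(T_1,\dots,T_r)P^i=0$$
with polynomials $Q_i$ over $\mathbb F$ and $Q_0\neq0$. If $P(Y,a)=0$, then $Q_0$ is an algebraic relation among $T_1(Y,a),\dots,T_r(Y,a)$. This contradicts Theorem 2. ∎

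### 4.2 Assembling the hitting set

Regard the test polynomials as polynomials in all $n$ variables. Suppose that they always have degree at most $\Lambda$, and that one explicit set $H_0\subseteq\mathbb F^n$ hits each of them. Construct $H$ as follows.

1. Interpolate a polynomial curve $\gamma:\mathbb F\to\mathbb F^n$ of degree less than $|H_0|$ through $H_0$.
2. Let $H_1$ be the image under $\gamma$ of $mL\Lambda|H_0|$ distinct field elements.
3. Fix a set $V$ of $\Delta+1$ field elements. Let $H$ consist of all points obtained from a point of $H_1$ by replacing at most $k$ coordinates by elements of $V$.

Each test polynomial restricts to a nonzero univariate polynomial on $\gamma$. The product of these restrictions has degree less than $mL\Lambda|H_0|$. So some point of $H_1$ is a common nonzero of all the test polynomials. Let $a$ be its $x'$-part.

By Lemma 5, $P(Y,a)$ is nonzero. It has degree at most $\Delta$, so it does not vanish on all of $V^r$. Thus $H$ hits $P$. Moreover,
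$$|H|\le|H_1|\,\big(1+n(\Delta+1)\big)^k\le m(3n\Delta)^k\,\Gamma,\qquad\text{where }\Gamma=L\Lambda|H_0|.\tag{8}$$

The construction does not need to know $P$, the variables $Y$, or the test polynomials. It remains to supply $\Lambda$ and $H_0$ in each case.

For (a)–(c) we use the theorem of Klivans and Spielman [KS]. Over any field, $n$-variate polynomials with at most $\sigma$ monomials and degree at most $\Lambda$ have an explicit hitting set of size $\operatorname{poly}(n,\sigma,\Lambda)$. Its coordinates are powers, with polynomially bounded exponents, of elements from any fixed set of polynomially many field elements.

All steps therefore need only polynomially many distinct field elements. They can be carried out in polynomial time over $\mathbb Q$ or over a large enough finite field.

### 4.3 Case (a): bounded degree

Take $D=\delta$. The $Y$-coefficients of the factors have degree at most $\delta$ in $x'$. Each test polynomial therefore has degree at most $\Lambda=\delta L\le(\delta+1)^{k+2}$, and at most $(n+1)^\Lambda$ monomials. Now [KS] and (8) give $\Gamma=n^{O((\delta+1)^{k+2})}$.

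The Corollary follows by taking $m\le S$ and $\Delta\le\delta S$.

### 4.4 Case (b): sparse factors of bounded individual degree

Take $D=kd$, so that $L=(kd+1)^{k+1}$. The $Y$-coefficients of any $k+1$ factors together contain at most $(k+1)s$ monomials in $x'$. Every monomial of a test polynomial is a product of at most $L$ of these.

So a test polynomial has at most $((k+1)s+1)^L$ monomials and degree at most $\Lambda=ndL$. Now [KS] and (8) give $\Gamma=n^{O(1)}(2ks)^{O(L)}$.

### 4.5 Case (c): divisors of sparse polynomials

Suppose that $f_j$ divides a nonzero polynomial $h_j$ with at most $s$ monomials and individual degree at most $d$. The sparsity bound of [BSV], combined with (b), would give quasi-polynomial size. To get polynomial size, we show that after a normalization every test polynomial *divides* a nonzero sparse polynomial.

**Normalization.** Let $f\mapsto f^*$ be the ring homomorphism $A[Y]\to A[X]$ given by $Y_i\mapsto X^{(d+1)^{i-1}}$. On polynomials of individual degree at most $d$, it only relabels the coefficients.

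Let $b_j\in A\setminus\{0\}$ be the leading coefficient of $(h_j/f_j)^*$. Apply Theorem 2, with $D=kd$, to the factors $b_jf_j$ in place of $f_j$. This multiplies each $T_i$ by a nonzero element of $A$, so the hypothesis still holds. After specializing $x'$, the new products are scalar multiples of the old ones. If the new products are algebraically independent, then so are the old ones. Hence Lemma 5 holds for the new test polynomials.

Over the algebraic closure of $\mathbb F(x')$, write
$$h_j^*=c_j\prod_{i=1}^{n_j}(X-\rho_{ji}),\qquad n_j<(d+1)^k .$$
By the choice of $b_j$, there is a subset $E_j\subseteq\{1,\dots,n_j\}$ such that
$$(b_jf_j)^*=c_j\prod_{i\in E_j}(X-\rho_{ji}).\tag{9}$$

**Symmetrization.** Fix a test polynomial $q$. It is the value of an integer polynomial $Q$ of degree at most $L$ at the coefficients of the polynomials (9), for $j$ in a set $J$ of size at most $k+1$. Here coefficient vectors are padded with zeros to length $(d+1)^k$.

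For each tuple $\mathbf E=(E'_j)_{j\in J}$ of subsets $E'_j\subseteq\{1,\dots,n_j\}$, let $q_{\mathbf E}$ be the value of $Q$ when $E'_j$ replaces $E_j$ on the right of (9). Put
$$\Pi(Z)=\prod_{\mathbf E}(Z-q_{\mathbf E}).$$
This product has at most $W=2^{(k+1)(d+1)^k}$ factors, and $\Pi(q)=0$.

View the coefficients of $\Pi$ formally, as integer polynomials in the $c_j$ and $\rho_{ji}$. They have three properties:

- For each $j$, they are symmetric in $\rho_{j1},\dots,\rho_{jn_j}$.
- Their total degree in the $c_j$ is at most $LW$.
- In each monomial, the exponent of each $\rho_{ji}$ is at most that of $c_j$.

A symmetric integer polynomial of degree at most $e$ in each variable is an integer polynomial of total degree at most $e$ in the elementary symmetric functions. So $c_j^e$ times such a polynomial in the $\rho_{ji}$ is an integer form of degree $e$ in the coefficients of $h_j^*$. Apply this to each group of roots. It follows that every coefficient of $\Pi$ is an integer polynomial of degree at most $LW$ in the $Y$-coefficients of the $h_j$, $j\in J$.

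**A sparse multiple.** In particular, $\Pi\in A[Z]$. Write $\Pi(Z)=Z^i(\tilde q+Z\,\Pi_1(Z))$ with $\tilde q\in A\setminus\{0\}$ and $\Pi_1\in A[Z]$. Since $q\ne0$ and $\Pi(q)=0$, we get $\tilde q=-q\,\Pi_1(q)$. Thus $q$ divides $\tilde q$.

As in (b), $\tilde q$ has at most $((k+1)s+1)^{LW}$ monomials and degree at most $\Lambda=ndLW$. Any point that hits $\tilde q$ also hits $q$, and $\deg q\le\Lambda$. Since $L=(kd+1)^{k+1}\le W$, we have $LW=2^{O(k(d+1)^k)}$. Now [KS] and (8) give the stated bound.

### 4.6 Case (d): sums of univariates

Take $D=d$. All $Y$-coefficients of a factor are scalars except the constant term, which is a sum of univariates in $x'$. Each test polynomial therefore has degree at most $\Lambda=dL$ and has the form $Q\circ\Phi$. Here $Q$ is a polynomial in $e\le k+1$ variables, and $\Phi:\mathbb F^n\to\mathbb F^e$ is a polynomial map of the form
$$\Phi(x)=\Phi(0)+\sum_{i=1}^n\Phi_i(x_i),\qquad\Phi_i(0)=0 .$$

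For $J\subseteq\{1,\dots,n\}$, let $X_J$ be the Zariski closure of the image under $\Phi$ of the points supported on $J$. Each $X_J$ is irreducible, and $X_J\subseteq X_{J\cup\{i\}}$.

Start with $J=\emptyset$, and add an index $i$ whenever $X_{J\cup\{i\}}\ne X_J$. Each addition raises the dimension, so the process stops with $|J|\le e$. At that point,
$$X_J+\Phi_i(c)\subseteq X_{J\cup\{i\}}=X_J\qquad\text{for all }i\notin J,\ c\in\mathbb F.$$
Adding the coordinates outside $J$ one at a time gives $\Phi(\mathbb F^n)\subseteq X_J$. Since $Q\circ\Phi\neq0$, the polynomial $Q$ does not vanish identically on $X_J$. Hence $Q\circ\Phi$ stays nonzero when the variables outside $J$ are set to zero.

We can therefore let $H_0$ consist of the points obtained from $0$ by replacing at most $k+1$ coordinates by elements of a fixed set of size $\Lambda+1$. Since $\Lambda\le(d+1)^{k+2}$, equation (8) gives $\Gamma=(nd)^{O(k^2)}$. This completes the proof of Theorem 1. ∎

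## 5. What remains open

The proof bypasses the rank and Sylvester–Gallai conjectures of [BMS] and [Gup] and does not settle them. It gives no efficient test when the factors are arbitrary sparse polynomials of large individual degree.

The exponent in Theorem 1(a) is exponential in $k$. So [SS] remains faster for $\delta=1$, and [DDS] remains faster in characteristic zero when $k$ grows quickly enough with the circuit size. It would be interesting to obtain hitting sets of size $S^{\operatorname{poly}(k,\delta)}$.
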